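# Extinction and Revival of the Bouncing-Ball Contributions to the Spectra of Tilted Stadium Billiards

Claude

*Autonomous unpublished manuscript*

## Abstract

The non-generic part of the level density of a tilted stadium is derived for the exact Dirichlet spectrum. The error is $O(k^\epsilon)$ in the wavenumber $k$, uniformly for small tilt angles $\varphi$. The first-order dephasing law of Primack and Smilansky is proved for $\varphi\lesssim k^{-1/2}$. Beyond this second critical angle the outcome depends on how the wide end of the billiard is closed: the bouncing-ball peaks either stay extinguished or revive with amplitude $\varphi k^{1/2}$. In a quarter stadium which widens towards its straight end, the mean square of the Weyl remainder is generically at least of order $\varphi k$. At zero tilt we obtain the lower bound on the Weyl remainder of the stadium conjectured by Sarnak.

# 1 Introduction

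A chaotic billiard with two parallel walls carries a continuous family of neutral "bouncing ball" orbits. The family has measure zero, yet it contributes a term of order $k^{1/2}$ to the level density, against order one for an unstable orbit. This term was found by Berry in the Sinai billiard [1], observed in a stadium-shaped microwave cavity [2], and calculated for the stadium by Sieber et al. [3]. Primack and Smilansky [4] asked what becomes of it when one wall, of length $b$, is tilted by an angle $\varphi$. Summing closed paths to first order in $\varphi$, they found that the $n$-th peak of the length spectrum fades once $\varphi$ exceeds $\pi/(2nkb)$.

Later semiclassical work treated general broken families [5] and diffraction at corners [6]. Prange, Narevich and Zaitsev [7] recovered the criterion of [4] from a transfer operator. They also noted a family of diameters in the smoothly joined tilted stadium (see also [8]) and constructed approximate states on it. These calculations come without error bounds.

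Rigorous trace formulas for families are available for fixed polygons [9] and for smooth billiards [10]. Eswarathasan, Polterovich and Toth [10] point out that their method does not cover even the untilted stadium, because its family ends on singular points of the boundary. They record Sarnak's conjecture that the Weyl remainder of the stadium is on average at least of order $k^{1/2}$. They also announce a different approach to it, of which we know no published account. The recent construction of bouncing-ball modes [11] concerns eigenfunctions rather than the trace.

In section 2 we prove a trace formula for the true levels, eqs. (15) and (16), which holds uniformly through and beyond the transition. It contains the law of [4], together with further terms which dominate it for $\varphi\gg k^{-1/2}$. We then derive lower bounds on the Weyl remainder, eqs. (18) and (19). Section 3 discusses which tilts remove the non-generic peaks.

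# 2 Theory

We first write the level density as a trace over the boundary and analyze the classical motion. We then show that diffraction affects only a few states, reduce the trace to closed orbits, and evaluate it.

The distance between the straight walls is $a$ at one end and $h$ at the other. We consider three ways of closing the ends.

- **I.** The trapezoid $0<x<b$, $0<y<a+(b-x)\tan\varphi$, with a half disc attached to each vertical side. Here $h=a+b\tan\varphi$.
- **II.** The convex hull of two discs with diameters $a$ and $h=a+2b\sin(\varphi/2)$, whose centres are $b$ apart on the $x$ axis.
- **III$_\pm$.** The quarter stadium bounded by the axes, the quarter circle of radius $a$ about $(b,0)$, and the segment from $(b,a)$ to $(0,h)$. Here $h=a\pm b\tan\varphi$.

In cases I and II, let $\Omega$ be the billiard and $G$ the trivial group. In case III, let $G$ be the group generated by the reflections in the axes, and $\Omega$ the union of the four images. The levels are then those of $\Omega$ which are odd under both reflections. The boundary of $\Omega$ consists of straight and circular *faces*. They meet at *junctions*, where the tangent turns by at most $2\varphi$.

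We fix a small $\epsilon>0$ and put
$$r_0=k^{-1+\epsilon},\qquad r=k^{-1/2+\epsilon}.$$
"Negligible" means $O(k^{-N})$, where $N$ may be chosen as large as we wish. To prove a bound uniformly on a compact interval of tilts, it suffices to prove it along every sequence $k\to\infty$, $\varphi\to\varphi_*$. We work along such a sequence.

We use two standard facts about the Dirichlet wave equation, and only in the plane, a half-plane or a disc.

**(P)** Propagation [12]. The high-frequency wavefront set of a retarded solution, up to the boundary, lies in that of its sources and boundary data and on the forward rays which they emit. Rays gliding along the boundary are included.

**(G)** Geometrical optics [12, 13]. Transversal emission and reflection are given to all orders by oscillatory integrals, uniformly in compact families. Gaussian data of width $k^{-1/2}$ produce a Gaussian beam, which is negligible at phase-space distance $r$ from its ray.

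## 2.1 Level Density

Let $f\in C_c^\infty(0,T)$ be a window in length. The part of the level density which it selects is
$$d_f(k)=\sum_j\frac1{2\pi}\int f(\ell)\,e^{i(k-k_j)\ell}\,d\ell . \tag{1}$$

As in [10], we pass to the boundary by Rellich's identity. Measure the position $q$ from the midpoint of the two centres, let $\nu$ be the outward normal, and put $w=q\cdot\nu$. This weight is positive and bounded below. For $u$ in the domain of the Dirichlet Laplacian,
$$\int_{\partial\Omega}w|\partial_\nu u|^2=2\kappa^2\|u\|^2+2\,\mathrm{Re}\langle(\Delta+\kappa^2)u,\,q\cdot\nabla u\rangle. \tag{2}$$
In particular, the normal derivatives $\psi_j$ of the real normalized eigenfunctions of $\Omega$ satisfy $\int w\psi_j^2=2k_j^2$.

Put $\tilde f=f+if'/k$. Let $v$ be the retarded wave in $\Omega$ with boundary values $\tilde f(-t)e^{-ikt}g$. Expanding $v$ in eigenfunctions gives
$$\mathsf Eg\equiv\frac{i}{2\pi k}\,\partial_\nu v\big|_{t=0}=\frac{-i}{2\pi k}\sum_j\frac{\langle g,\psi_j\rangle\psi_j}{k_j}\int\sin(k_j\ell)\tilde f(\ell)e^{ik\ell}d\ell. \tag{3}$$
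Let $\Pi=|G|^{-1}\sum_{\sigma\in G}(\det\sigma)\,\sigma$ and $\mathsf W=w\Pi\mathsf E$. An integration by parts and the bound $\#\{k_j\le\kappa\}=O(\kappa^2)$ yield
$$\mathrm{Tr}\,\mathsf W=\frac1\pi\sum_j\int\cos(k_j\ell)\,(f+k^{-2}f'')\,e^{ik\ell}d\ell=d_f(k)+O(1), \tag{4}$$
where the sum is over the levels of the billiard.

Apply (2) to a combination of eigenfunctions with $|k_j-\kappa|\le1$. It gives $\|\partial_\nu u\|\le C\kappa\|u\|$, as in [14]. Summing over unit windows in (3), we find $\|\mathsf E\|=O(1)$. Moreover, $\mathsf E$ has a symmetric kernel, and has rank $O(k^2)$ up to a term of negligible trace norm.

This gives a *counting rule*. Suppose $\|\mathsf B\|\le1$ and $\mathsf B^*\mathsf W\mathsf B$ is negligible on a subspace of codimension $D\ge1$. Then
$$\mathrm{Tr}\,\mathsf B^*\mathsf W\mathsf B=O(D). \tag{5}$$

In (3) we may replace $v$ by any approximate solution with negligible errors. This follows from the energy estimate and from (2) with $\kappa=0$.

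## 2.2 Classical Dynamics of the Deformed Billiards

A *ray* is a unit-speed path in $\overline\Omega$ which is straight in the interior, is reflected specularly on the faces, and follows an arc when tangent to it. At a junction its direction $p$ may undergo up to two reflections, one in the tangent of each adjacent face. Rays therefore branch only finitely often in finite time.

A limit of rays, even with varying $\varphi$, is again a ray. Indeed, near a junction a ray meets each straight face at most once, and repeated reflections on an arc there have vanishing total deflection.

We use boundary coordinates $z=(s,\xi)$, where $\xi=\cos\theta$ and $\theta$ is the angle with the face. A ray is *steep* if it meets the boundary only at angles greater than $10\varphi$. It is *closed* if it returns to a $G$-image of its initial point $z$. Let $\mathcal K$ be the compact set of initial points of closed rays with length in $\operatorname{supp}f$.

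An *itinerary* $\omega$ is a sequence of faces, together with an element $\sigma\in G$ which maps the last face to the first. Continuing the faces to full lines and circles defines an analytic return map $\Phi_\omega$.

We call a tilt *admissible* for $f$ if three conditions hold.

1. Every ray through a point of $\mathcal K$ is steep for $|t|\le2T$.
2. No two boundary points on these rays are conjugate.
3. For closed rays from $\mathcal K$, $\det(1-D\Phi_\omega)\neq0$ unless $\omega$ is *neutral*.

There are two kinds of neutral itinerary. The first is an even number of flights along a diameter of one arc. The second has only straight faces, and the product of its reflections with $\sigma$ rotates directions by $2j\varphi$, with $j$ an integer and $|2j\varphi|<1$.

Suppose that $\operatorname{supp}f$ contains no multiple of
$$\Lambda=\pi a+2b .$$
We claim that all sufficiently small tilts are admissible. At $\varphi=0$ the only rays which are not steep run around the boundary. They close only at multiples of $\Lambda$, so condition 1 holds.

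For the other conditions we use the defocusing argument [15]. At a collision with an arc, let $2\lambda$ be the length of the chord which the ray cuts from the disc. Let $\varrho$ be the radius of curvature of the incident wavefront, positive if it diverges. Reflection changes $1/\varrho$ by $-2/\lambda$. If $\varrho\in[\lambda,\infty]$, the front therefore focuses at a distance between $\lambda/2$ and $\lambda$, which is an interior point.

Both discs lie in the stadium, so the flights before and after the collision have length at least $2\lambda$. The distance to the next arc collision is thus $\tau\ge\lambda+\lambda'$, with equality only for a single flight between two points of the same arc. At that collision
$$\varrho'\in[\tau-\lambda,\ \tau-\lambda/2]\subset[\lambda',\infty).$$
A fan issued from a boundary point reaches its first arc with $\varrho\ge2\lambda$. It therefore never focuses on the boundary, which is condition 2.

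If $\tau>\lambda+\lambda'$ somewhere on a closed ray, the interval $[\lambda,\infty]$ is mapped into its interior, and the ray is hyperbolic. Any other closed ray meets only straight faces, or only one arc.

In the first case, $D\Phi_\omega$ has the double eigenvalue $+1$ or $-1$ according as the product of reflections with $\sigma$ preserves or reverses orientation. In the second case all reflections change $p_x$ in the same sense, so the ray must be the diameter joining the ends of the arc. Transverse displacements obey $x_{i+1}=-2x_i-x_{i-1}$, and the double eigenvalue is $+1$ only for an even number of flights. This proves condition 3. By compactness, all three conditions persist for $\varphi\le\varphi_0(a,b,f)$.

We next list the neutral families which exist for $\varphi>0$. Diameters form a family only on the large arc of billiard II, which subtends $\pi+\varphi$.

Between the straight walls of I and II, every reflection turns the ray towards the wide end. In III$_-$, every reflection turns it away from the axis $x=0$. None of these billiards has a family on straight faces.

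Billiard III$_+$ has many. They are instances of the perpendicular periodic orbits of right triangles [16]. Unfold the wedge about its apex. Take coordinates $(X,Y)$ centred there, so that the end wall and its mirror image form the segment $X=R$, $|Y|<h$, with $R=h\cot\varphi$.

Consider the ray which is reflected at $(R,Y)$ from the direction $(\sin m\varphi,\cos m\varphi)$ into $(-\sin m\varphi,\cos m\varphi)$, for an integer $m\ge1$. Its two legs are perpendicular to the wall images at polar angles $\mp m\varphi$. Their feet lie at distances $R\cos m\varphi\mp Y\sin m\varphi$ from the apex, inside the convex polygonal line formed by the images of the end wall. The ray retraces itself at both feet, and it avoids the arc if $h\cos((m+1)\varphi)>a$.

Letting $0<Y<h$, we obtain a family $\mathcal F_m$ whose period and area (width times period) are
$$L_m=4R\sin m\varphi,\qquad \mathcal A_m=hL_m\sin m\varphi . \tag{6}$$

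For lengths below $T$ and small $\varphi$, every family on straight faces is within $O(\varphi)$ of the vertical and crosses $x=0$. Their total area is therefore $O(\varphi)$. The deflections $\pm2\varphi$ at the $n$ collisions in $\Omega$ must cancel, so $n$ is even. For $n=2$ the ray is perpendicular to two parallel faces, and the family is $\mathcal F_1$.

## 2.3 Waves at the Junctions

Assume from now on that $\varphi_*$ is admissible, and let $\mathcal K$ refer to $\varphi_*$. We shall not calculate any diffracted wave. We remove these waves by imposing a small number of linear conditions.

Suppose a function of at most three variables depends linearly on $g$. Suppose also that a region consists of $D$ cells, in whose scaled coordinates all derivatives of the function are $O(k^C)\|g\|$, with $C$ independent of the order. Subdivide each cell by a factor $k^\epsilon$ in each variable. Require a Taylor polynomial of high fixed degree to vanish at one point of each small cell. The function is then negligible in the region, for all $g$ in a subspace of codimension $O(k^{3\epsilon}D)$.

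We apply this in two ways.

* For the waves $v$ constructed below, $e^{ikt}v$ varies on the scale $1/k$ in space and on the scale $1$ in time. Thus $O(k^{5\epsilon})$ conditions make $v$ negligible within $r_0/2$ of a junction. We call this *clearing* the junction.
* At distance $d$ from a junction, the barrier bound $O(k^Cd^{3/4})$ on the eigenfunctions and local elliptic estimates give $|\partial_s^m\psi_j|\le C_mk^Cd^{-1/4}(k+1/d)^m$ for $k_j\le2k$. The region where $d$ is below a high power of $1/k$ is negligible in $L^2$. Using cells of size $\min(d,1/k)$ elsewhere, we see from (5) that the region $d\le2r_0$ contributes $O(k^{5\epsilon})$ to the trace.

On the rest of the boundary take a partition of unity $\sum\chi^2$. It contains $O(\log k)$ functions $\chi_d$, each supported at distance comparable to $d$ from a junction $P$, with $r_0\le d\le r$. It also contains one function $\chi_*$ for the interior of each face. Let $g_z$ be the normalized Gaussian packet of width $k^{-1/2}$ at $z$. Then
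$$\begin{aligned}\mathrm{Tr}\,\chi_d\mathsf W\chi_d&=\frac k{2\pi}\int\langle\mathsf W\chi_de^{ik\xi s},\chi_de^{ik\xi s}\rangle\,d\xi,\\ \mathrm{Tr}\,\chi_*\mathsf W\chi_*&=\frac k{2\pi}\int\langle\mathsf W\chi_*g_z,\chi_*g_z\rangle\,dz.\end{aligned} \tag{7}$$
We label the states in the first integral by $z=(P,\xi)$. For any fixed $c>0$, the range $|\xi|>1+c$ is negligible by ellipticity, because $kr_0=k^\epsilon$.

**Claim.** Each $z_0\notin\mathcal K$ with $|\xi_0|\le1$ has a fixed neighbourhood $U$ which contributes $O(k^{5\epsilon})$ to each integral in (7).

This contribution is $\mathrm{Tr}\,\mathsf B^*\mathsf W\mathsf B$, where $\mathsf B$ forms superpositions of the states labelled by $U$ and $\|\mathsf B\|\le1$. Cut the envelope $\tilde f$ into short pieces, so that the data emit small pulses. We follow a pulse along the finitely many rays from $z_0$. Away from the junctions, finite speed of propagation reduces this to (P). At a junction $P$ there are two cases. In both we use that a cutoff on the scale $r_0$ changes wave vectors only by $o(k)$.

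*(a) The ray arrives steeply.* The pulse is a free wave. After clearing $P$, its boundary values split into two parts, one on each face, both vanishing near $P$. Cancel each part by the outgoing wave (G) of its own face.

This wave is an integral over $s'$ and $\xi$ with phase $k(S(q,\xi)-s'\xi)$, defined in a full neighbourhood of $P$. Here $\partial_\xi S$ is the launching point of the ray through $q$. For $q$ on the other face, this point lies beyond $P$, so
$$|\partial_\xi S-s'|\ge c(r_0+|q-P|).$$
The higher $\xi$ derivatives of $S$ are $O(|q-P|)$. Each integration by parts therefore gains $k^{-\epsilon}$, and the wave is negligible on the other face. The incident wave and the two outgoing waves together satisfy the boundary condition.

*(b) The ray is nearly tangent to both faces.* Say it passes from face 1 to face 2. Let $M_1,M_2$ be the half-planes or discs bounded by these faces. Let $s$ be arclength on $\partial M_2$ measured from $P$, extended as a constant along normals. Near $P$, the domain $\Omega$ coincides with $M_1$ for $s<0$ and with $M_2$ for $s>0$.

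The pulse is a solution $v_1$ in $M_1$. Clear $P$, and let $\chi_1(s)$ fall from 1 to 0 over $|s|\le r_0/100$. The source $H=\Box(\chi_1v_1)$ lies in $M_2$ once its negligible part near $P$ is deleted. Its wave vectors are those of the pulse and of its mirror image in face 1. Its frequencies in $s$ therefore exceed $k/2$, up to negligible terms.

Let $v_2$ be the retarded solution of $\Box v_2=-H$ in $M_2$, and clear $P$ for it too. Since $M_2$ is invariant under shifts of $s$, the frequencies of $v_2$ also exceed $k/2$. The sum $\chi_1v_1+v_2$ continues the pulse in $\Omega$, provided that $v_2$ is negligible for $s<-r_0/50$ during the passage.

By (P), this holds for $s\le-c$ with any small fixed $c>0$. For the remaining range, consider the flux
$$\mathcal J(s)=\mathrm{Im}\iint\bar v_2\,\partial_sv_2\,d\mu\,dt.$$
Here $d\mu$ is length along the normal, divided by the distance from the centre if $M_2$ is a disc. The integral extends over a space-time neighbourhood of the passage, on whose edges (P) makes $v_2$ negligible for $s\le0$. By the wave equation, $\mathcal J$ is constant up to negligible terms where $H=0$. Hence it is negligible for $-2c<s<-r_0/100$.

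Take $\chi_2(s)$ supported in this interval and equal to 1 on $[-c,-r_0/50]$. Since the frequencies are positive,
$$\frac k3\|\chi_2v_2\|^2\le\mathrm{Im}\langle\partial_s(\chi_2v_2),\chi_2v_2\rangle=\int\chi_2^2\,\mathcal J\,ds \tag{8}$$
up to negligible terms. This proves what was required. By (P), the continued pulse follows rays as defined in section 2.2.

The same arguments cover emission when $z_0$ itself lies at a junction. Steep emission is treated by the estimate in (a). Otherwise the emitted wave plays the part of $v_1$ or $v_2$, according as it moves towards $P$ or away from it.

There are finitely many passages. So, after $O(k^{5\epsilon})$ conditions, the wave stays in a prescribed neighbourhood of the rays from $z_0$, provided $U$ and the pulses are small enough. None of these rays reaches $Gz_0$ at a length in $\operatorname{supp}f$. Hence $\mathsf B^*\mathsf W\mathsf B$ is negligible on this subspace, and (5) proves the Claim.

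By compactness we may now restrict (7) to an arbitrarily small fixed neighbourhood of $\mathcal K$, with total error $O(k^{6\epsilon})$. All rays from this neighbourhood are uniformly transversal and have finitely many itineraries.

## 2.4 Reduction to Closed Orbits

By condition 2, the position of any later collision has a non-zero derivative with respect to the initial $\xi$. Consequently, for small $\delta$, the values of $\xi$ for which a ray can lead from within $\delta$ of one junction to within $\delta$ of another, or of the same one, have measure $O(\delta)$.

Consider first the states in (7) at distance $d\le Cr$ from a junction $P$. Each is a superposition of packets $g_{z'}$ with $z'$ within
$$\delta=Cr+k^{\epsilon/2}/(kd)$$
of $(P,\xi)$. Outside a set of $\xi$ of measure $O(\delta)$, none of these packets collides near a junction again before time $T$. The sum of their Gaussian beams is then the solution, since it is negligible on the adjacent face by (a). It does not return to the support of the state or its images, so the matrix element is negligible. The exceptional $\xi$ contribute $O(kd\delta)=O(k^{2\epsilon})$.

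The remaining states are packets $g_z$ at distance more than $C_1r$ from the junctions, with $C_1$ large. Call $z$ *free* if its forward ray has no collision within $r$ of a junction before time $T$. For free $z$, (G) gives $\mathsf Eg_z$.

We may discard those $z$ whose past and future, up to time $T$, both contain a collision within $C_1r$ of a junction. By the measure estimate above and the invariance of $ds\,d\xi$, they fill an area $O(r^2)$. They therefore contribute $O(kr^2)=O(k^{2\epsilon})$.

If $z$ is neither discarded nor free, its past stays $C_1r$ away from the junctions. Because the kernel of $\mathsf E$ is symmetric, the matrix element can then be calculated with the backward beam. It is negligible unless the backward ray returns within $r$ of $Gz$. But in that case the forward ray would follow the repetitions of this nearly closed segment within a distance $Cr$. For $C_1$ large it would be free, contrary to assumption. So these points contribute negligibly.

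We have obtained
$$d_f(k)=\sum_\omega I_\omega+O(k^{6\epsilon}),\qquad I_\omega=\frac{\det\sigma}{|G|}\,\frac k{2\pi}\int_{U_\omega}\langle w\mathsf E_\omega g_z,g_z\rangle\,dz. \tag{9}$$
Here $U_\omega$ is the set of retained free points which follow $\omega$, and $\mathsf E_\omega$ is the geometrical-optics operator for the continued faces.

The integrand is bounded, and is negligible unless $|\Phi_\omega z-z|\le r$. If $\omega$ is not neutral, condition 3 confines such $z$ to an area $O(r^2)$. Then $I_\omega=O(k^{2\epsilon})$.

## 2.5 Calculation of the Non-Generic Contributions to the Level Density

Define
$$\Theta(L)=(2\pi)^{-3/2}\sqrt{k/L}\;f(L)\,e^{i(kL-\pi/4)}. \tag{10}$$
To leading order, a boundary point emits $-2ik\sin\theta$ times the free Green's function $e^{i(kL+\pi/4)}/\sqrt{8\pi kL}$. Each intermediate reflection gives a factor $-1$, and each focus a factor $-i$. The normal derivative on arrival gives $2ik\sin\theta'$.

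On straight faces, a fan spreads by $L$ per unit angle. The same holds in absolute value along a diameter, by the recurrence in section 2.2. For a neutral itinerary the reflection signs and $\det\sigma$ multiply to $+1$. Hence (3) gives
$$(\det\sigma)\,\mathsf E_\omega(s,s)=2(-i)^\gamma\sin\theta\sin\theta'\;\Theta(L(s))+O(k^{-1/2}). \tag{11}$$
The number of foci is $\gamma=0$ on straight faces, and $\gamma=2n-1$ for $2n$ flights along a diameter.

Integrating the projector on $g_z$ over $\xi$ with the measure $k\,d\xi/2\pi$ gives multiplication by a unit Gaussian of width $k^{-1/2}$. Put $r_1=k^\epsilon r$. Suppose that, where the integrand of (9) matters, $U_\omega$ agrees with a strip $\{s\in J\}$ up to an area $O(r_1^2)$. Then
$$I_\omega=\frac{2(-i)^\gamma}{|G|}\int_Jw\sin\theta\sin\theta'\,\Theta(L(s))\,ds+O(k^{4\epsilon}). \tag{12}$$

*Diameters.* The nearly fixed points have $|\xi|\le Cr$. The set $J$ consists of the points of the arc whose antipodes also lie on the arc. It has zero length except in billiard II, where it consists of two intervals of length $h\varphi/2$. The weights $w$ at antipodal points add up to $h$, so
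$$I_\omega=i(-1)^n\varphi h^2\,\Theta(2nh)+O(k^{4\epsilon}). \tag{13}$$

*Straight faces, $\varphi\le r_1$.* Along the ray $p_x$ changes by $O(\varphi)$. A nearly closed ray therefore has $|\xi|=O(r_1)$, and moves sideways by $O(r_1)$. Apart from an area $O(r_1^2)$ at the ends of the walls, it simply bounces $n$ times in the wedge, and $J$ is the whole wall.

The length of the closed path is $2\sin n\varphi$ times the distance from the apex. It varies linearly along the wall from $2n'a$ to $2n'h$, where $n'=n+O(\varphi^2)$. The weights $w/|G|$ of the straight faces add up to $a+O(\varphi)$. The sum of the integrals (12) is thus
$$2ab\;\Theta\big(n(a+h)\big)\,\frac{\sin nk(h-a)}{nk(h-a)}+O(k^{4\epsilon}). \tag{14}$$
Freezing the amplitudes costs $O(k^{1/2}\varphi)$. So does replacing $n'$ by $n$, since this changes phases by $O(k\varphi^2)$ in a term of size $O(k^{-1/2}/\varphi)$. In this range the new families have total weight $O(k^{1/2}\varphi)=O(k^{2\epsilon})$, so adding them does not change the error.

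*Straight faces, $\varphi>r_1$.* Now the explicit term in (14) is $O(1)$. An itinerary with $j\ne0$ turns directions by much more than $r$, and is negligible.

If $j=0$, the product of reflections is a translation, and $\xi$ must lie within $Cr$ of its direction. Each collision point is an affine function of $s$ with non-zero slope, and moves by $O(r)$ over this range of $\xi$. Hence (12) applies, with $J$ the cross-section of the periodic family.

Let a family of the quarter billiard have width $W$ and primitive period $L_{\mathcal F}$. Its $i$-th collision with the tilted wall supplies an interval of length $W/\sin\theta_i$. Summation by parts along the orbit gives $\sum_i2w_i\sin\theta_i=L_{\mathcal F}$. The $m$-th repetition therefore contributes $\mathcal A_{\mathcal F}\Theta(mL_{\mathcal F})$, with $\mathcal A_{\mathcal F}=WL_{\mathcal F}$. This is the familiar area weight [17].

Collecting the terms and renaming $\epsilon$, we arrive at the main result.

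**Trace formula.** *Let $a,b>0$, and let the support of $f\in C_c^\infty(0,\infty)$ contain no multiple of $\pi a+2b$. There is a $\varphi_0>0$ such that, for every $\epsilon>0$ and uniformly in $0\le\varphi\le\varphi_0$ and $k\ge1$,*
$$d_f(k)=2ab\sum_{n\ge1}\Theta\big(n(a+h)\big)\,\frac{\sin nk(h-a)}{nk(h-a)}+d_{\rm new}(k)+O(k^\epsilon), \tag{15}$$
*where*
$$d_{\rm new}(k)=\begin{cases}0&\text{in I and III}_-,\\[2pt] i\varphi h^2\sum_{n\ge1}(-1)^n\,\Theta(2nh)&\text{in II},\\[2pt] \sum_{\mathcal F}\mathcal A_{\mathcal F}\sum_{m\ge1}\Theta(mL_{\mathcal F})&\text{in III}_+.\end{cases} \tag{16}$$
*The last sum runs over the oriented primitive families on straight walls, and is omitted at $\varphi=0$. It vanishes near odd multiples of $2a$. Near $4a$ it equals $2h^2\sin2\varphi\;\Theta(4h\cos\varphi)$.*

## 2.6 Application to the Counting Function

Let $\mathcal R(k)$ be the number of levels below $k$ minus Weyl's area and perimeter terms. Suppose that $f=1$ near $L$ and that $d_f=\mathcal A\,\Theta(L)+o(k^{1/2})$. For $\eta\in C_c^\infty(1,2)$, the Fourier transform of $\eta(k/K)k^{-1/2}e^{-ikL}$ is concentrated near $L$. After an integration by parts we may therefore replace $d\mathcal R$ by $d_f\,dk$. This gives
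$$\lim_{K\to\infty}\frac1K\int\eta(k/K)\,e^{-ikL}\,\frac{\mathcal R(k)}{\sqrt k}\,dk=\frac{\mathcal A\,e^{-3\pi i/4}}{(2\pi L)^{3/2}}\int\eta . \tag{17}$$

At $\varphi=0$ we can always take $L=2a$, since $2a<\Lambda$. Thus, for every stadium of width $a$ with straight sides of length $b$,
$$\liminf_{K\to\infty}\frac1K\int_K^{2K}\frac{|\mathcal R(k)|}{\sqrt k}\,dk\ge\frac{2ab}{(4\pi a)^{3/2}} . \tag{18}$$
This proves Sarnak's conjecture in the form stated in [10], for Dirichlet conditions.

Now fix the tilt in billiard III$_+$. We wish to use all the families $\mathcal F_m$ with
$$m\le M=\Big\lfloor c\sqrt{b/(a\varphi)}\Big\rfloor,$$
where $c$ is a small absolute constant and $0<\varphi<c^2\min(a/b,b/a)$. Their lengths grow as $\varphi\to0$, so admissibility must be checked again.

We first show that, for all but countably many $b$, every closed ray of length $L_m$ meets the axis $x=0$ with $|p_x|\le4\sin m\varphi$. There are countably many combinatorial types of closed ray, each given by its faces, junctions and gliding arcs. For each type, the values of $b$ and of the vertices which violate the assertion form a semialgebraic set. If its projection on $b$ were infinite, it would contain an interval over which a violating ray could be chosen differentiably [18].

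When $b$ increases, the faces on the right and left move with velocities $V=(\pm1,0)$. The junctions $(0,\pm h)$ move with $V=(0,\pm\tan\varphi)$. Sliding a regular vertex along its face does not change the length to first order, and a gliding arc has constant length. Using (6) and $R=b+a\cot\varphi$,
$$4\sin m\varphi=\frac{dL_m}{db}=\sum_{\rm flights}p\cdot(V_{\rm end}-V_{\rm start}).$$
A flight which misses the axis contributes zero, and one which meets it contributes at least $|p_x|$. So the ray satisfies the assertion after all, and the projection is finite.

Take such a non-exceptional $b$, and $T=10aM$. Follow any ray from the crossing point for $|t|\le3T$. Its angle with the vertical changes by $2\varphi$ per collision, and collisions are at least $2a$ apart. The angle thus stays $O(M\varphi)$, and $|x|\le CM^2a\varphi<b/2$ if $c$ is small.

These rays are steep and meet only straight faces. Hence $\varphi$ is admissible for a narrow window about $L_m$, and sections 2.3 to 2.5 apply. All families of the same length enter with the same phase, so (17) holds with $\mathcal A\ge\mathcal A_m$.

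Bessel's inequality for the frequencies $\pm L_m$ now gives, for all but countably many $b$ in the stated range,
$$\liminf_{K\to\infty}\frac1K\int_K^{2K}\frac{\mathcal R(k)^2}{k}\,dk\ \ge\ 2\sum_{m\le M}\frac{\mathcal A_m^2}{(2\pi L_m)^3}=\frac{h\tan\varphi}{16\pi^3}\sum_{m\le M}\sin m\varphi\ \ge\ c'\,b\varphi, \tag{19}$$
where $c'>0$ is an absolute constant.

# 3 Results and Discussion

The first term of (15) is the large-$k$ form of eq. (18) of [4]. At the critical angle $\pi/(2nkb)$ found there, it has fallen to about $2/\pi$ of its untilted value. Eq. (15) shows that this transition takes place in the exact spectrum. The first peak is covered for all $a$ and $b$. Every peak is covered when $b/a$ is algebraic, as for the cavity of [2], because $2na$ is then never a multiple of $\pi a+2b$.

The formula also describes what happens after the transition. The envelope of a peak has the following order of magnitude, up to the error $O(k^\epsilon)$.

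| Tilt | I and III$_-$ | II (every $n$) and III$_+$ ($n=2$) |
|---|---|---|
| $\varphi\ll k^{-1}$ | $k^{1/2}$ | $k^{1/2}$ |
| $k^{-1}\ll\varphi\ll k^{-1/2}$ | $k^{-1/2}/\varphi$ | $k^{-1/2}/\varphi$ |
| $k^{-1/2}\ll\varphi\le\varphi_0$ | $O(k^\epsilon)$ | $\varphi k^{1/2}$ |

A displacement of one wavelength only starts the suppression. Bringing the envelope down to the level of the unstable orbits requires a tilt of order $k^{-1/2}$, up to factors $k^\epsilon$. In II and III$_+$ this tilt is also optimal, since a larger one makes the peaks grow again.

At fixed tilt, the first-order theory predicts a decay like $k^{-1/2}$. In II and III$_+$ the peaks in the table instead approach fractions of about $a\varphi/2b$ and $2a\varphi/b$ of their untilted heights.

The effect on the counting function of III$_+$ is larger than these fractions suggest. For even $m$, the feet of the families (6) cover the lower wall except near the arc. Most of the former bouncing-ball orbits are thus still periodic, with periods up to order $\sqrt{ab/\varphi}$. By (19), the long families keep the root mean square of the remainder above a constant times $\sqrt{b\varphi k}$.

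These results are asymptotic. We have not estimated $\varphi_0$ or the error constants, and we have made no numerical test. Eq. (15) does not cover the lengths of the orbit which glides around the boundary, and (19) is only a lower bound.

We conclude that the success of a tilt in removing the bouncing-ball peaks is decided at the wide end of the billiard. The peaks are removed when that end is closed by an exact semicircle, or by a quarter circle in the desymmetrized billiard. They return at high energy when the cap is joined smoothly, and the peak at length $4a$ returns when the wide end is a straight wall.
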